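\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The edge of the Sherrington--Kirkpatrick spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scale of the extreme energy levels of the Sherrington--Kirkpatrick model. The gap between the ground state and the next level is of order $N^{-1/2}$, and the $n$-th level lies at a distance of order $N^{-1/2}(\log n)^{3/2}$ from the ground state, over the whole range of $n$. No normalization turns these levels into those of the Random Energy Model. The mechanism is marginal stability, which we prove down to the scale of single spins: the number of local fields below $\ep$ is of order $N\ep^2$ whenever $N^{-1/2}\ll\ep\le1$. We also show that the cheapest excitation flipping at least $k$ spins costs an energy of order $\sqrt{k/N}$, and that the avalanches of the ground state are scale free. The proofs do not use the Parisi formula.
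\end{abstract}

\maketitle

\section{Introduction}

H.~Bauke and S.~Mertens \cite{BM} found numerically that neighbouring energy levels of a disordered system look like those of the Random Energy Model (REM). This local REM conjecture was proved, for energies not too far from the centre of the spectrum, in \cite{BCMN} and \cite{BK}. G.~Ben Arous, V.~Gayrard and A.~Kuptsov \cite{BGK} then turned to extreme levels, keeping only a random cloud of about $2^M$ of the $2^N$ configurations. For the Sherrington--Kirkpatrick (SK) model they showed that the largest energies in the cloud are Poissonian if $M=o(N)$, and that this fails, in their normalization, when $M$ is a small multiple of $N$. Exponentially large clouds were recently treated in \cite{CF} for linear Hamiltonians.

These results leave out the true edge of the spectrum, $M=N$. It was already noted in \cite{BM} that the REM picture should not be expected there. Physicists have long predicted what replaces it. According to Thouless, Anderson and Palmer \cite{TAP} and Palmer and Pond \cite{PP}, the ground state is \emph{marginally stable}: it has as many weakly held spins as it can have without becoming unstable. The density of local fields should then vanish linearly at zero, the weakest field should be of order $N^{-1/2}$, and the entropy should be quadratic in the temperature; see \cite{MW} for a review. The replica method also predicts the energies of large excitations \cite{FP} and a power law for the jumps of the ground state \cite{LMW}.

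On the rigorous side, much is known at fixed temperature or fixed energy per spin. Near-ground states at macroscopic distance from each other were studied in \cite{CHL,ACZ}. The Parisi measure is supported on an interval $[0,q_\beta]$ for every $\beta>1$ \cite{Lop}, with $1-q_\beta$ of order $\beta^{-2}$, and it has full support at zero temperature \cite{Che,OAI}. The limiting overlap law was identified in \cite{AL}. Such statements do not separate individual levels. General isolation arguments \cite{BV} bound the first gap from below by a power of $N$, but not by the right one. For pure spherical models the extremal critical values are Poissonian \cite{SZ}. We know of no earlier determination of the scale of the extreme levels of the SK model.

Let $J=(J_{ij})$ be a symmetric $N\times N$ matrix with zero diagonal, whose entries above the diagonal are independent centred Gaussians of variance $1/N$. The Hamiltonian is
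\begin{equation}
H_N(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad \sigma\in\{-1,1\}^N .
\end{equation}
We identify $\sigma$ with $-\sigma$, and write $d(\sigma,\tau)\le N/2$ for the resulting Hamming distance. The ground state $\sigma^*$ is the almost surely unique maximizer of $H_N$. We list the values of $H_N(\sigma^*)-H_N(\sigma)$ as
\[
0=E_0<E_1<\dots<E_{2^{N-1}-1}.
\]
Throughout, $N$ is large, and $c,C$ denote positive absolute constants which may change from line to line.

In the REM with the same variance, $E_1$ is of order one and $E_n$ is of order $\log n$. In the SK model both the scale and the growth are different.

\begin{thm}[The edge of the spectrum]\label{edge}
(i) For all $t>0$,
\[
\PP(\sqrt N E_1\le t)\le Ct,\qquad \PP(\sqrt N E_1\ge t)\le Ce^{-ct}.
\]
(ii) For all $2\le n<2^{N-1}$,
\[
\PP\Bigl(c(\log n)^{3/2}\le\sqrt N E_n\le C(\log n)^{3/2}\Bigr)\ge1-Cn^{-c}.
\]
\end{thm}

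\begin{rem}
Part (ii) says that the logarithm of the number of levels within $x$ of the ground state is of order $N^{1/3}x^{2/3}$, for $N^{-1/2}\ll x\le N$. This is the microcanonical form of the quadratic law for the entropy.
\end{rem}

The theorem has the following consequences for the questions of \cite{BGK}.

\begin{cor}[Breakdown of REM universality at the edge]\label{rem}
(i) There is no affine normalization, deterministic or random, under which the largest levels of $H_N$ converge jointly to the largest atoms of a Poisson process with exponential intensity.

(ii) Let $X$ contain each point of $\{-1,1\}^N$ independently with probability $2^{M-N}$, independently of $J$. If $M\to\infty$ and $N-M\to\infty$, then with probability tending to one
\[
c\,\frac{(N-M)^{3/2}}{\sqrt N}\le H_N(\sigma^*)-\max_{\sigma\in X}H_N(\sigma)\le C\,\frac{(N-M)^{3/2}}{\sqrt N}.
\]
\end{cor}

The exponents come from the local fields $h_i=\sigma_i^*\sum_jJ_{ij}\sigma_j^*\ge0$. Let
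\[
W(\ep)=\#\{i:h_i\le\ep\}
\]
be the number of $\ep$-soft spins.

\begin{thm}[Marginal stability at all scales]\label{marg}
For all $0<\ep\le1$,
\[
\PP\bigl(cN\ep^2\le W(\ep)\le CN\ep^2\bigr)\ge1-Ce^{-cN\ep^2}.
\]
\end{thm}

The same mechanism controls collective excitations of every size. Put
\[
\Gamma_k=\min\{H_N(\sigma^*)-H_N(\sigma):d(\sigma,\sigma^*)\ge k\}.
\]
Let also $J(t)=J\cos t+J'\sin t$, where $J'$ is an independent copy of $J$. As $t$ varies, the ground state of $J(t)$ jumps. We call a jump over a distance $j$ an \emph{avalanche of size $j$}.

\begin{thm}[Droplets and avalanches]\label{drop}
There is an absolute constant $Q$ such that the following holds for all $1\le k\le cN$.

(i) For all $t>0$,
\[
\PP\bigl(\Gamma_k\le t\sqrt{k/N}\bigr)\le Ct,\qquad \PP\bigl(\Gamma_k\ge t\sqrt{k/N}\bigr)\le Ce^{-ct}.
\]
(ii) The expected number of avalanches in the time interval $[0,1]$ with size in $[k,Qk]$ lies between $c\sqrt N$ and $C\sqrt N$.
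\end{thm}

Thus all scales carry comparable numbers of avalanches. This is the analogue, for a change of the couplings, of the power law with exponent one predicted in \cite{LMW} for a change of the external field.

\begin{rem}
Our results give orders of magnitude. We do not prove that $\sqrt NE_1$ has a limit law, and we treat only Gaussian pair interactions.
\end{rem}

The physical argument for the upper bound in Theorem~\ref{marg} is that too many soft spins could gain energy by flipping together. It treats their couplings as typical, although the ground state was selected using those couplings. We bound the effect of this selection by an exact monotonicity property and a bootstrap. For the lower bound we show that a shortage of soft spins at one scale is entropically unfavourable. We move a few local fields down to that scale, and protect the ground state by raising the others slightly. This is a Peierls-type argument, combined with a configuration-dependent shift of the kind used in Mermin--Wagner arguments \cite{Ric}. We also use Pr\'ekopa's theorem \cite{Pre} and the finite case of Ekeland's variational principle \cite{Eke}.

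Section~\ref{soft} contains the upper bounds on the soft spins and their couplings. Theorem~\ref{marg} is proved in Section~\ref{lower}. In Section~\ref{levels} we prove Theorem~\ref{drop}(i), Theorem~\ref{edge} and Corollary~\ref{rem}. The avalanches are counted in Section~\ref{aval}.

\section{Estimates on the soft spins}\label{soft}

For $S\subset[N]=\{1,\dots,N\}$, a vector $u$ and a matrix $A$, we write $u(S)=\sum_{i\in S}u_i$ and $A[S]=\sum_{i,j\in S}A_{ij}$. The restrictions to $T$ are denoted by $u_T$ and $A_T$, and $\|A\|$ is the operator norm. We set
\[
\ep_k=\sqrt{k/N}.
\]
From now on $h_i=\sum_jJ_{ij}$, and $W$ is defined using these fields. Put
\begin{equation}\label{cut}
\Delta(S)=\sum_{i\in S,\,j\notin S}J_{ij}=h(S)-J[S].
\end{equation}
Flipping the spins of $S$ in the configuration $\one=(1,\dots,1)$ lowers $H_N$ by $2\Delta(S)$. A \emph{cut} is a pair $\{S,S^c\}$ of nonempty sets. We represent it by a side $S$ with $|S|\le N/2$. For a function $f$ on cuts let
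\[
\K(f)=\{J:\Delta(S)\ge f(S)\text{ for all cuts }S\},\qquad \K=\K(0),\qquad
\Psi(f)=\log\frac{\PP(\K(f))}{\PP(\K)} .
\]
Pr\'ekopa's theorem states that marginals of log-concave functions are log-concave. Hence \emph{$\Psi$ is concave}.

The law of $J$ is invariant under the gauge transformations $J_{ij}\mapsto\sigma_iJ_{ij}\sigma_j$. Therefore $\PP(\K)=2^{1-N}$, and the matrix $(\sigma^*_iJ_{ij}\sigma^*_j)$ has law $\PP^*=\PP(\,\cdot\,|\K)$. All statements about $E_n$, $\Gamma_k$ and $W$ can thus be proved under $\PP^*$, with $\sigma^*=\one$.

To count levels we will also need a relaxed conditioning. For an integer $0\le\kappa\le N$ let
\[
f_\kappa(S)=\ep_\kappa\min(|S|,\kappa),\qquad \PP^\kappa=\PP(\,\cdot\,|\K(-f_\kappa)).
\]
Thus $\PP^0=\PP^*$. Each $\PP^\kappa$ is invariant under permutations of the sites, and under it $\Delta(S)\ge-\ep_\kappa|S|$ for every $S$.

We use Gaussian concentration: if $F$ is a $1$-Lipschitz function of independent standard Gaussians, then $\EE e^{t(F-\EE F)}\le e^{t^2/2}$ for all real $t$. The norm $\|J_T\|$ is $\sqrt{2/N}$-Lipschitz in this sense, and $\EE\|J_T\|\le4\ep_{|T|}$. The last bound follows from Jensen's inequality and the bound $2\sqrt n$ for the expected top eigenvalue of an $n\times n$ GOE matrix with unit off-diagonal variance \cite{DS}. In particular the gauge invariant event $\Omega=\{\|J\|\le8\}$ satisfies
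\begin{equation}\label{Omega}
\PP(\Omega^c)\le e^{-4N},\qquad \PP^\kappa(\Omega^c)\le e^{-3N}.
\end{equation}
On $\Omega$ we have $\|h\|_2\le8\sqrt N$ and $|h([N])|\le8N$.

The main result of this section says that soft spins are few, and that their couplings are Gaussian up to a bounded factor per spin.

\begin{thm}\label{upper}
Let $\max(\kappa,1)\le k\le N$.

(i) For all $\ep\ge\ep_k$ we have $\|W(\ep)\|_{L^k(\PP^\kappa)}\le CN\ep^2$ and
\[
\PP^\kappa(W(\ep)\ge CN\ep^2)\le2e^{-N\ep^2}.
\]
(ii) If $1\le|T|\le\min(k,N/2)$ and $F\ge0$ is measurable, then
\begin{equation}\label{dens}
\EE^\kappa[F(h_T,J_T);\Omega]\le C^k\int_{[-\ep_k,\infty)^T}\bigl(\EE F(u,J_T)^2\bigr)^{1/2}\prod_{i\in T}(|u_i|+\ep_k)\,du .
\end{equation}
\end{thm}

The expectation on the right of \eqref{dens} is the unconditioned one. The proof relies on two lemmas.

\begin{lem}\label{mono}
Let $1\le|T|=j\le N/2$, and let $\varphi$ be the joint density of $j$ independent centred Gaussians of variance $1-j/N$. Under $\PP^\kappa$ the pair $(h_T,J_T)$ has law
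\[
q(u,A)\,\varphi(u-A\one)\,du\;\PP(J_T\in dA),
\]
where $q(u,A)$ is a nondecreasing function of the numbers $u(U)-A[U]$, $U\subset T$.
\end{lem}

\begin{proof}
For $i\in T$ let $y_i=\sum_{l\notin T}J_{il}$, so that $y=h_T-J_T\one$. Under $\PP$ the following three objects are independent: the matrix $J_T$; the vector $y$, which has density $\varphi$; and the collection $\Xi$ formed by $J_{T^c}$ and the variables $J_{il}-y_i/(N-j)$, $i\in T$, $l\notin T$.

For a set $S$ put $U=S\cap T$, $s=|S\setminus T|/(N-j)$ and $\Delta_T(U)=\sum_{i\in U,\,l\in T\setminus U}J_{il}$. Then
\[
\Delta(S)=\Delta_T(U)+(1-s)\,y(U)+s\,y(T\setminus U)+\Xi(S),
\]
where $\Xi(S)$ depends only on $\Xi$. Since $\Delta(U)=\Delta_T(U)+y(U)$ and $\Delta_T(U)=\Delta_T(T\setminus U)$, this reads
\[
\Delta(S)=(1-s)\Delta(U)+s\Delta(T\setminus U)+\Xi(S).
\]
So the conditional probability of $\K(-f_\kappa)$ given $(h_T,J_T)$ is a nondecreasing function of $(\Delta(U))_{U\subset T}$. Dividing it by $\PP(\K(-f_\kappa))$ gives $q$.
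\end{proof}

The second lemma is a quantitative form of the stability argument of \cite{PP}.

\begin{lem}\label{unstable}
If $N\ep^2\ge1$ and $|T|=m\ge802N\ep^2$, then
\[
\PP\bigl(J[U]\le2\ep|U|\text{ for all }U\subset T\bigr)\le\exp\Bigl(-\frac{c\,m^2}{N\ep^2}\Bigr).
\]
\end{lem}

\begin{proof}
Let $r=\lceil400N\ep^2\rceil$, so that $2r\le m$. For $V\subset T$ with $|V|=2r$ let $Y_V=\max_{U\subset V}J[U]$. Split $V$ into halves $G$ and $G'$, and take
\[
U=G\cup\Bigl\{l\in G':\sum_{i\in G}J_{il}>0\Bigr\}.
\]
This set is independent of $J_G$ and $J_{G'}$, so $\EE Y_V\ge\EE J[U]=\sqrt{2/\pi}\;r\ep_r$. On the event in the lemma, $Y_V\le4r\ep\le r\ep_r/5$.

Let $Y$ be the average of $Y_V$ over all $V$. On our event, $Y\le\EE Y-r\ep_r/2$. A given pair of sites lies in at most a fraction $(2r/m)^2$ of the sets $V$, so $|\partial Y/\partial J_{il}|\le8r^2/m^2$. The squared Lipschitz constant of $Y$, as a function of standard Gaussians, is therefore at most $32r^4/(Nm^2)$. Gaussian concentration gives the bound $\exp(-m^2/(256r))$.
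\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix $N$ and $\kappa$. Let $D$ be the smallest number, not less than $2$, such that $\|W(\ep)\|_{L^k(\PP^\kappa)}\le DN\ep^2$ for all admissible $k$ and all $\ep\ge\ep_k$. It is finite because $W\le N$. We first prove \eqref{dens} with $CD$ in place of $C$, and then use this to bound $D$.

\medskip
\noindent 1. {\bf Density estimate.} Let $j=|T|$. By permutation invariance and H\"older's inequality, for any numbers $t_i\ge\ep_k$,
\begin{equation}\label{holder}
\PP^\kappa(h_i\le t_i,\ i\in T)\le\Bigl(\frac2N\Bigr)^j\EE^\kappa\prod_{i\in T}W(t_i)\le\prod_{i\in T}2D\min(t_i,1)^2 .
\end{equation}
Fix $(u,A)$ with $\|u\|_2\le8\sqrt N$ and $\|A\|\le8$. Put
\[
\ell=\|A\|+\ep_k,\qquad v_i=|u_i|+\ell,\qquad w_i=\min(v_i,1/v_i).
\]
Let $\mathcal R$ be the set of pairs $(u',A')$ with $\|A'\|\le8\ep_k$ and $u'_i-u_i-8\ell\in[0,w_i]$ for all $i\in T$. On $\mathcal R$,
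\[
u'(U)-A'[U]\ge u(U)+\|A\|\,|U|\ge u(U)-A[U],\qquad U\subset T.
\]
Hence $q(u',A')\ge q(u,A)$ by Lemma~\ref{mono}.

Next we compare the Gaussian factors. Let $y=u-A\one$ and $y'=u'-A'\one$. Then $y'-y=z+z'$ with $0\le z_i\le w_i$ and $\|z'\|_2\le16\ell\sqrt k$. We have $\|y\|_2\le16\sqrt N$, $w_i\le1$, $|u_i|w_i\le1$ and $\ell\le9$. It follows that
\[
\langle y,z\rangle\le9k,\qquad \langle y,z'\rangle\le C\ell\sqrt{Nk},\qquad \|z+z'\|_2^2\le C(k+\ell k).
\]
Both $k$ and $\ell k$ are at most $\ell\sqrt{Nk}$. Therefore $\varphi(y')\ge e^{-C\ell\sqrt{Nk}}\varphi(y)$. Since $\PP(\|J_T\|\le8\ep_k)\ge1/2$, we obtain
\[
\PP^\kappa\bigl((h_T,J_T)\in\mathcal R\bigr)\ge\tfrac12\,q(u,A)\varphi(y)\,e^{-C\ell\sqrt{Nk}}\prod_{i\in T}w_i .
\]
On $\mathcal R$ we also have $u'_i\le9v_i$. By \eqref{holder} the left side is at most $(CD)^j\prod_i\min(v_i,1)^2$. Now $\min(v_i,1)^2/w_i=v_i\le(\ell/\ep_k)(|u_i|+\ep_k)$, and $(\ell/\ep_k)^j\le e^{\ell\sqrt{Nk}}$. We conclude that
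\[
q(u,A)\,\varphi(u-A\one)\le(CD)^k\,e^{C\sqrt{Nk}\|A\|}\prod_{i\in T}(|u_i|+\ep_k).
\]
By Gaussian concentration, $\EE e^{2C\sqrt{Nk}\|J_T\|}\le e^{C'k}$. Also $h_i\ge-\ep_k$ under $\PP^\kappa$. The Cauchy--Schwarz inequality now gives \eqref{dens} with the factor $(CD)^k$.

\medskip
\noindent 2. {\bf Bootstrap.} Let $\ep\ge\ep_k$ and $K\ge802$, and let $m$ be an integer with $KN\ep^2\le m\le N/2$. Suppose that $h_i\le\ep$ on a set $T$ of size $m$. Then, $\PP^\kappa$-almost surely, $|h_i|\le\ep$ on $T$ and $J[U]=h(U)-\Delta(U)\le2\ep|U|$ for all $U\subset T$. We apply Step 1, with $m$ in place of $k$, and Lemma~\ref{unstable}. Since $\ep\le\ep_m$,
\[
\PP^\kappa(W(\ep)\ge m,\ \Omega)\le\binom Nm(CD)^m(4\ep_m^2)^me^{-cKm}\le\bigl(C'De^{-cK}\bigr)^m .
\]
Choose $K=C''\log D$ with $C''$ so large that the right side is at most $e^{-m}$. By \eqref{Omega}, and because $W\le N$,
\[
\PP^\kappa(W(\ep)\ge2m)\le2e^{-m}\qquad\text{for all integers }m\ge KN\ep^2 .
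\]
Hence $\|W(\ep)\|_{L^k(\PP^\kappa)}\le C(KN\ep^2+k)\le C'KN\ep^2$. By the definition of $D$ this means that $D\le\max(2,C\log D)$. So $D$ and $K$ are bounded by absolute constants, and both assertions follow.
\end{proof}

We will use repeatedly the inequality
\begin{equation}\label{binom}
\binom Nj\ep_k^{2j}\le\frac{k^j}{j!}\le e^k .
\end{equation}
The next lemma bounds the interaction energy of all sets at once. It allows a random set of fields to be lowered, which will be needed in Section~\ref{lower}.

\begin{lem}\label{inter}
There is an absolute constant $C_2\ge1$ with the following property. Let $1\le k\le N$ and $0<\eta\le\ep$. Let $J$ have law $\PP^*$, and let $T$ be a random subset of $\{i:h_i\le\ep\}$ such that, given $J$, each set $U$ is contained in $T$ with probability at most $(4\eta^2/\ep^2)^{|U|}$. Put $\tilde h_i=\eta$ for $i\in T$ and $\tilde h_i=h_i$ otherwise. Then, with probability at least $1-Ce^{-k}$,
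\begin{equation}\label{G2}
J[S]\le\tfrac1{10}\tilde h(S)+C_2|S|\,\ep_{|S|\vee k}\qquad\text{for all }|S|\le N/2 .
\end{equation}
\end{lem}

\begin{proof}
Fix $S$ of size $j\ge1$. Put $n=j\vee k$ and $\theta=n/(j\ep_n)\ge1/\ep_n$. Since $\tilde h\ge0$, the indicator that $S$ violates \eqref{G2} is at most
\[
e^{-C_2n}\,e^{\theta J[S]}\,e^{-\tilde h(S)/(10\ep_n)} .
\]
We average the last factor over $T$, by summing over the possible values of $S\cap T$. The result is at most $\prod_{i\in S}G(h_i)$, where $G$ vanishes on $(-\infty,0)$ and
\[
G(u)=e^{-u/(10\ep_n)}+\frac{4\eta^2}{\ep^2}\,e^{-\eta/(10\ep_n)}\one_{\{u\le\ep\}},\qquad u\ge0 .
\]
We have
\[
\int G(u)(u+\ep_n)\,du\le C\ep_n^2+4(\eta^2+\eta\ep_n)e^{-\eta/(10\ep_n)}\le C'\ep_n^2 .
\]
Under $\PP$ the variable $\theta J[S]$ is a centred Gaussian of variance at most $2n$. We apply \eqref{dens} with $n$ in place of $k$, and then \eqref{binom}. The probability that $\Omega$ holds and some set of size $j$ violates \eqref{G2} is thus at most $C^ne^{-C_2n}$. For $C_2$ large this is at most $e^{-2n}$. Summing over $j$ and using \eqref{Omega} proves the lemma.
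\end{proof}

For $1\le k\le N$ let $\A_k$ be the event that $\K\cap\Omega$ holds, that
\begin{equation}\label{G1}
W(\ep)\le C_1N\ep^2\qquad\text{for all }\ep\ge\ep_k,
\end{equation}
and that \eqref{G2} holds with $\tilde h=h$. These events increase with $k$. We apply Theorem~\ref{upper}(i) at the scales $2^l\ep_k$, $l\ge0$, and Lemma~\ref{inter} with $T=\emptyset$. For a suitable absolute constant $C_1$ this gives
\begin{equation}\label{good}
\PP^*(\A_k)\ge1-Ce^{-k}.
\end{equation}

\section{Proof of Theorem \ref{marg}}\label{lower}

The upper bound is contained in Theorem~\ref{upper}(i), the statement being trivial when $N\ep^2<1$. For the lower bound we move the local fields.

Under $\PP$ the vector $h$ is Gaussian with covariance $\frac{N-2}NI+\frac1N\one\one^{t}$. Let $p$ be its density, and let $J^\perp=J-\EE[J|h]$, which is independent of $h$. We use $(h,J^\perp)$ as coordinates for $J$. For $|S|=j$, the covariance of $\Delta(S)$ and $h_i$ is $(N-j)/N$ if $i\in S$, and $j/N$ otherwise. A direct computation then gives
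\begin{equation}\label{regr}
\Delta(S)=\alpha_jh(S)+\alpha_{N-j}h(S^c)-B(S),\qquad \alpha_j=\frac{(N-j)(N-j-1)}{(N-1)(N-2)},
\end{equation}
where $B(S)$ depends only on $J^\perp$. For $1\le j\le N/2$,
\begin{equation}\label{alpha}
\tfrac14\le\alpha_j\le1,\qquad 0\le\alpha_{N-j}\le2j^2/N^2 .
\end{equation}

All the maps below send $(h,J^\perp)$ to $(h',J^\perp)$, and $\Delta'$ denotes the new value of $\Delta$. They act on each field by a strictly increasing function. By the change of variables formula, such a map multiplies the measure $\PP$ by the factor
\begin{equation}\label{factor}
\frac{p(h')}{p(h)}\prod_i\frac{\partial h'_i}{\partial h_i}.
\end{equation}
The inverse covariance of $h$ is $\frac N{N-2}\bigl(I-\frac{\one\one^t}{2N-2}\bigr)$. Hence on $\K\cap\Omega$, provided that all $|h_i'-h_i|\le16$,
\begin{equation}\label{gauss}
\log\frac{p(h')}{p(h)}\ge-C\sum_i(1+h_i)|h'_i-h_i| .
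\end{equation}

The following function is used to raise the fields:
\[
\psi_k(u)=\frac{\ep_k^3}{(u+\ep_k)^2},\qquad u\ge0 .
\]
Note that $0<\psi_k\le1$ and $-2\le\psi_k'<0$. The next lemma shows that this shift is cheap, and that it reaches every cut of low energy.

\begin{lem}\label{raise}
On $\A_k$ the following statements hold.

(i) $\sum_i|\psi_k'(h_i)|+\sum_i(1+h_i)\psi_k(h_i)\le Ck$.

(ii) If $S$ is a cut with $\Delta(S)\le f_k(S)$, then at least half of the sites $i\in S$ satisfy $\psi_k(h_i)\ge c_3f_k(S)/|S|$, where $c_3>0$ is an absolute constant.
\end{lem}

\begin{proof}
A dyadic decomposition and \eqref{G1} give $\sum_i(h_i+\ep_k)^{-3}\le CN/\ep_k$. The left side of (i) is at most $C\ep_k^3\sum_i\bigl(1+(h_i+\ep_k)^{-3}\bigr)$, which proves (i).

For (ii), let $j=|S|$ and $n=j\vee k$. By \eqref{cut} and \eqref{G2},
\[
\tfrac9{10}h(S)\le\Delta(S)+C_2j\ep_n\le(C_2+1)j\ep_n .
\]
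So at least half of the sites of $S$ have $h_i\le C\ep_n$. At these sites $\psi_k(h_i)\ge c\ep_k^3/\ep_n^2=c\ep_kk/n=cf_k(S)/j$.
\end{proof}

The key step is that an abundance of soft spins passes from one scale to a smaller one with no loss in the constant.

\begin{prop}\label{descent}
There are absolute constants $0<b\le1/512$ and $L$, a power of two, such that for every $0<\ep\le16$ the event
\[
\B_\ep=\bigl\{W(\ep)\ge bN\ep^2,\ \text{ and }W(t)<bNt^2\text{ for }t=\ep/2,\ep/4,\dots,\ep/L\bigr\}
\]
satisfies $\PP^*(\B_\ep)\le Ce^{-cN\ep^2}$.
\end{prop}

\begin{proof}
We choose first $b$ small, then a constant $C_3$, and finally $L$ large. Until $L$ is chosen, the constants $C$ do not depend on it. Put
\[
\eta=\ep/L,\qquad k=\lceil bN\eta^2\rceil,\qquad m=\lceil bN\ep^2\rceil .
\]
We may assume that $bN\eta^2\ge1$, since otherwise the assertion is trivial. Then $k\le2bN\eta^2$, $m\le2bN\ep^2\le N$, and $L^2k/2\le m\le2L^2k$.

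\medskip
\noindent 1. {\bf The map.} On $\B_\ep$ the set $R=\{i:\ep/2<h_i\le\ep\}$ has at least $\frac34bN\ep^2\ge\frac38L^2k$ elements. Let $T$ be a uniformly chosen $k$-element subset of $R$ on $\B_\ep$, and let $T=\emptyset$ elsewhere. Lemma~\ref{inter} applies to $T$.

Call a $k$-element subset of $R$ \emph{good} if \eqref{G2} holds for the corresponding $\tilde h$. Let $\B'$ be the part of $\B_\ep\cap\A_k$ on which at least half of these subsets are good. By Markov's inequality and \eqref{good},
\begin{equation}\label{Bprime}
\PP^*(\B_\ep\setminus\B')\le Ce^{-k}.
\end{equation}

For $J\in\B'$ and a good set $T$, define
\[
h_i'=\begin{cases}2h_i/L,& i\in T,\\ h_i+\psi(h_i),& i\notin T,\end{cases}
\qquad
\psi(u)=\Bigl(2\eta-\frac u2\Bigr)_++\frac{C_3}{L^2}\,\psi_m(u).
\]
For large $L$ we have $-3/4\le\psi'\le0$. The new fields lie in $(\eta,2\eta]$ on $T$ and exceed $2\eta$ off $T$. So $h'$ determines $T$, and then it determines $h$. Moreover $h'\ge\tilde h$.

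We show next that $\Delta'(S)\ge0$ for every cut $S$. Let $j=|S|$.

\medskip
\noindent 2. {\bf Small cuts.} Let $j\le m$ and $n=j\vee k$. By \eqref{cut}, \eqref{regr} and \eqref{alpha},
\[
B(S)\le J[S]+\alpha_{N-j}h(S^c)\le J[S]+16j^2/N .
\]
Since $T$ is good and $h'\ge\tilde h\ge0$, this gives
\begin{equation}\label{small}
\Delta'(S)\ge\tfrac14h'(S)-B(S)\ge\tfrac18h'(S)-(C_2+16)\,j\ep_n .
\end{equation}
On $\B_\ep$, for every real $t\in[\eta,\ep/2]$,
\[
\#\{i:h'_i\le t\}\le k+W(t)\le6bNt^2 .
\]
Take $t=\ep_n/\sqrt{12b}$, which is at most $\ep/2$ because $n\le m$. If $t<\eta$, then all the new fields exceed $t$. If $t\ge\eta$, then $n\ge12bN\eta^2>k$, so $n=j$, and at most $j/2$ of the new fields are at most $t$. In both cases
\[
h'(S)\ge jt/2=j\ep_n/\sqrt{48b}.
\]
We fix $b$, depending only on $C_2$, so small that the right side of \eqref{small} is nonnegative.

\medskip
\noindent 3. {\bf Large cuts.} Let $m<j\le N/2$. By \eqref{regr} and \eqref{alpha},
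\[
\Delta'(S)\ge\Delta(S)-k\ep+\tfrac14\sum_{i\in S\setminus T}\psi(h_i).
\]
Here $f_m(S)=m\ep_m\ge\frac12L^2\sqrt b\,k\ep$, which is at least $k\ep$ for large $L$. So $\Delta'(S)\ge0$ if $\Delta(S)>f_m(S)$.

Otherwise Lemma~\ref{raise}(ii) applies, since $\A_k\subset\A_m$. At least $j/2-k\ge j/4$ sites of $S\setminus T$ satisfy $\psi_m(h_i)\ge c_3f_m(S)/j$. Hence
\[
\tfrac14\sum_{i\in S\setminus T}\psi(h_i)\ge\frac{c_3C_3}{16L^2}\,f_m(S)\ge\frac{c_3C_3\sqrt b}{32}\,k\ep .
\]
With $C_3=32/(c_3\sqrt b)$ we again get $\Delta'(S)\ge0$. Thus the image of the map lies in $\K$.

\medskip
\noindent 4. {\bf Entropy.} On $\B'$ we have $W(4\eta)\le16k$. By Lemma~\ref{raise}(i) and the bound $m\le2L^2k$,
\[
\sum_i|\psi'(h_i)|+\sum_i(1+h_i)|h_i'-h_i|\le C(1+C_3)k .
\]
Also $\log(1+x)\ge2x$ for $-3/4\le x\le0$. By \eqref{gauss}, the factor \eqref{factor} is therefore at least $(2/L)^ke^{-C_4k}$, where $C_4$ does not depend on $L$.

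Each $J\in\B'$ has at least $\frac12\binom{|R|}k\ge\frac12(3L^2/8)^k$ good sets. The images that belong to different sets $T$ are disjoint subsets of $\K$. Consequently
\[
\PP(\K)\ge\tfrac12\Bigl(\frac{3L}4\Bigr)^ke^{-C_4k}\,\PP(\B').
\]
We take $L$ so large that $3L/4\ge e^{C_4+1}$. Then $\PP^*(\B')\le2e^{-k}$. Together with \eqref{Bprime} this proves the proposition.
\end{proof}

We can now finish the proof of Theorem~\ref{marg}. Let $N^{-1/2}\le\ep\le1$.  Suppose that $\Omega$ holds, and that $\B_t$ fails for every power of two $t\in[\ep,16]$. By Proposition~\ref{descent} and \eqref{Omega}, this has $\PP^*$-probability at least $1-Ce^{-cN\ep^2}$.

On $\Omega$ we have $W(16)\ge3N/4\ge bN\cdot16^2$. Whenever a power of two $t\in[\ep,16]$ satisfies $W(t)\ge bNt^2$, so does a power of two in $[t/L,t/2]$. Starting from $t=16$ we therefore reach a scale $t\in[\ep/L,\ep)$ with this property. Hence $W(\ep)\ge bN\ep^2/L^2$. This finishes the proof of Theorem~\ref{marg}. \qed

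\medskip
Below, $c_1$ denotes the constant $b/L^2$ of this lower bound.

\section{Proof of Theorem \ref{edge}}\label{levels}

Since $E_1=\Gamma_1$, part (i) of Theorem~\ref{edge} is the case $k=1$ of Theorem~\ref{drop}(i). We prove the latter first. It rests on two propositions.

\begin{prop}\label{cost}
There is an absolute constant $\theta_0>0$ such that, for $1\le k\le N$,
\[
\Psi(\theta f_k)\ge-C\theta k\quad(0\le\theta\le\theta_0),\qquad
\Psi(-\theta f_k)\le C\theta k\quad(\theta\ge0).
\]
\end{prop}

\begin{proof}
Since $\Psi$ is concave and $\Psi(0)=0$, it suffices to show that $\Psi(\theta_0f_k)\ge-Ck$. Since $f_k$ increases with $k$, we may assume that $k$ is so large that $\PP^*(\A_k)\ge1/2$.

On $\A_k$ apply the map $h'_i=h_i+\psi_k(h_i)/4$. No $\Delta(S)$ decreases. If $\Delta(S)\le f_k(S)$, then $\Delta'(S)\ge c_3f_k(S)/32$ by Lemma~\ref{raise}(ii) and \eqref{alpha}. So the image lies in $\K(\theta_0f_k)$ with $\theta_0=\min(1,c_3/32)$. By Lemma~\ref{raise}(i) and \eqref{gauss}, the factor \eqref{factor} is at least $e^{-Ck}$. Hence $\PP(\K(\theta_0f_k))\ge\frac12e^{-Ck}\PP(\K)$.
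\end{proof}

\begin{prop}\label{exist}
There is an absolute constant $x_0$ such that $\PP^*(\Gamma_k\ge2x_0\ep_k)\le1/2$ for all $1\le k\le cN$.
\end{prop}

\begin{proof}
Since $\Gamma_k$ increases with $k$, we may assume that $k$ exceeds a large constant. Put
\[
a=4C_2\ep_k,\qquad \delta=\frac2{Na^2}\le\frac18,
\]
and fix a constant $Y\ge6$ with $c_1Y\ge48C_1+2$. We take $k/N$, and hence $a$, sufficiently small in terms of these constants. In particular $Ya\le1$. By \eqref{good} and Theorem~\ref{marg}, the event
\[
\A=\A_k\cap\{W(Ya)\ge c_1NY^2a^2\}
\]
has $\PP^*(\A)\ge3/4$.

Let $g$ be the continuous function which equals $2a-u$ on $[0,4a]$, is affine on $[4a,Ya]$, and vanishes on $[Ya,\infty)$. Then $|g|\le2a$, and $g(u)\ge2a-u$ for all $u\ge0$. Consider the map $h'_i=h_i+\delta g(h_i)$. On $\A$, by \eqref{G1},
\begin{equation}\label{total}
\sum_i|h'_i-h_i|\le2\delta a\,W(Ya)\le4C_1Y^2a=:x_0\ep_k .
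\end{equation}
The logarithm of the Jacobian is at least
\[
-2\delta W(4a)+\frac\delta Y\bigl(W(Ya)-W(4a)\bigr)\ge\delta Na^2(c_1Y-48C_1)\ge4 .
\]
By \eqref{gauss} and \eqref{total}, $\log(p(h')/p(h))\ge-2$ when $a$ is small. So the factor \eqref{factor} is at least $e^2$ on $\A$.

We claim that the map sends $\A\cap\{\Gamma_k\ge2x_0\ep_k\}$ into $\K$. On this event the cuts of size at least $k$ have $\Delta(S)\ge x_0\ep_k$, and they stay nonnegative by \eqref{total}. Let now $|S|=j<k$. By \eqref{alpha} and \eqref{total}, the term $\alpha_{N-j}h(S^c)$ in \eqref{regr} changes by at most
\[
\frac{2j^2}{N^2}\cdot2\delta a\,C_1NY^2a^2\le\frac{\delta aj}4,
\]
if $k/N$ is small. There are two cases.

If $h(S)\le aj$, then $\alpha_jh(S)$ increases by at least $\frac14\delta(2aj-h(S))\ge\delta aj/4$. So $\Delta'(S)\ge\Delta(S)\ge0$.

If $h(S)>aj$, then \eqref{G2} gives $\Delta(S)\ge\frac9{10}aj-\frac14aj$. The map decreases $\Delta(S)$ by at most $\frac94\delta aj\le\frac9{32}aj$. Again $\Delta'(S)\ge0$.

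The claim shows that $\PP^*(\A\cap\{\Gamma_k\ge2x_0\ep_k\})\le e^{-2}<1/4$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}(i)]
On $\K(\theta f_k)$ we have $\Gamma_k\ge2\theta k\ep_k$. Proposition~\ref{cost} with $\theta=t/(2k)$ gives $\PP^*(\Gamma_k<t\ep_k)\le Ct$ for $t\le2\theta_0$. For larger $t$ this bound is trivial.

The function
\[
t\longmapsto\log\PP^*(\Gamma_k\ge t)=\Psi\bigl(\tfrac t2\one_{\{|S|\ge k\}}\bigr),\qquad t\ge0,
\]
is concave and vanishes at zero. By Proposition~\ref{exist} it is at most $-\log2$ at $t_1=2x_0\ep_k$. Hence $\PP^*(\Gamma_k\ge t)\le2^{-t/t_1}$ for $t\ge t_1$.
\end{proof}

To count levels, we attach each of them to an approximate local maximum. For $\theta>0$ consider the metric
\[
\rho(\sigma,\tau)=2\theta\ep_k\min(d(\sigma,\tau),k).
\]
Call $\tau$ a \emph{summit} if $H_N(\tau')\le H_N(\tau)+\rho(\tau,\tau')$ for all $\tau'$. The configuration $\one$ is a summit exactly on $\K(-\theta f_k)$. By gauge invariance,
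\begin{equation}\label{summit}
\EE\,\#\{\text{summits}\}=e^{\Psi(-\theta f_k)} .
\end{equation}
Given $\sigma$, let $\tau$ maximize $H_N(\cdot)-\rho(\sigma,\cdot)$. By the triangle inequality,
\begin{equation}\label{ekeland}
\tau\text{ is a summit, and }\rho(\sigma,\tau)\le H_N(\tau)-H_N(\sigma).
\end{equation}
This is Ekeland's principle.

\begin{proof}[Proof of Theorem \ref{edge}(ii)]
We bound $E_n$ first from below and then from above.

\medskip
\noindent 1. {\bf Lower bound.} Let $1\le k\le N/2$ and $\theta=1$. Let $Z_k$ be the number of configurations with $H_N(\sigma)>H_N(\sigma^*)-2k\ep_k$. By \eqref{ekeland}, each of them is at distance less than $k$ from a summit $\tau$, and it satisfies $H_N(\tau)-H_N(\sigma)\le2k\ep_k$. By gauge invariance,
\[
\EE[Z_k;\Omega]\le e^{\Psi(-f_k)}\Bigl(1+\sum_{1\le|S|<k}\PP^k\bigl(\Delta(S)\le k\ep_k,\ \Omega\bigr)\Bigr).
\]
The indicator of $\{\Delta(S)\le k\ep_k\}$ is at most $e^ke^{(J[S]-h(S))/\ep_k}$. Under $\PP$ the variance of $J[S]/\ep_k$ is at most $2k$. So \eqref{dens}, with $\kappa=k$, bounds each term of the sum by $C^k\ep_k^{2|S|}$. By \eqref{binom} and Proposition~\ref{cost},
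\[
\EE[Z_k;\Omega]\le e^{C_5k}
\]
for an absolute constant $C_5\ge1$.

Take $k=\lfloor\log n/(2C_5)\rfloor$. We may assume that $k\ge1$, the theorem being trivial for bounded $n$. Markov's inequality gives
\[
\PP\bigl(\sqrt NE_n<2k^{3/2}\bigr)=\PP(Z_k>n)\le n^{-1/2}+e^{-4N}.
\]

\medskip
\noindent 2. {\bf Upper bound.} Let $m=\lceil\log_2(n+1)\rceil$. If $m>c_1N/2$, it suffices to note that $E_n\le8N$ on $\Omega$. Otherwise put $\ep=\ep_m/\sqrt{c_1}\le1$. By Theorem~\ref{marg}, with $\PP^*$-probability at least $1-Ce^{-cm}$ there is a set $T$ of size $m$ on which $h_i\le\ep$.

By \eqref{dens}, \eqref{binom} and Gaussian concentration, the probability that $\Omega$ holds and some such $T$ has $\|J_T\|>x\ep_m$ is at most $C^me^{-(x-4)^2m/8}$. This is at most $e^{-m}$ for a large constant $x$. Outside these exceptional events, every $U\subset T$ satisfies
\[
\Delta(U)\le m\ep+m\|J_T\|\le Cm^{3/2}/\sqrt N .
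\]
These subsets give $2^m>n$ distinct configurations, so $\sqrt NE_n\le Cm^{3/2}$. The proof of Theorem~\ref{edge} is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rem}]
(i) The ratio $E_n/E_1$ does not depend on the normalization. For a Poisson process with exponential intensity, the corresponding ratio divided by $\log n$ is tight as $n\to\infty$. By Theorem~\ref{edge}, uniformly in $N$,
\[
\frac{E_n}{E_1\log n}\ge\frac{c\sqrt{\log n}}t
\]
with probability at least $1-Cn^{-c}-Ce^{-ct}$. The two statements are incompatible.

(ii) Each level is represented in $X$ independently, with a probability between $2^{M-N}$ and $2^{M-N+1}$. So the index $n$ of the first level represented is independent of $J$, and $\log_2n=(1+o(1))(N-M)$ in probability. It remains to apply Theorem~\ref{edge}(ii).
\end{proof}

\section{Scale invariance of the avalanches}\label{aval}

In this section we prove Theorem~\ref{drop}(ii). The linear forms $\Delta(S)$ that belong to different cuts are not proportional. Hence $\Psi$ is differentiable at zero. Put
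\[
\lambda(S)=-\frac{\partial\Psi}{\partial f(S)}(0)\ge0 .
\]
Then $\PP(\K)\lambda(S)$ is the density of $\Delta(S)$ at zero, multiplied by the probability, given $\Delta(S)=0$, that all the other cuts are positive. Let $\lambda_j$ be the sum of $\lambda(S)$ over the cuts of size $j$, and put
\[
\Lambda_k=\sum_{j\le N/2}\min(j,k)\,\lambda_j .
\]

\begin{lem}\label{flux}
We have $\Lambda_k\le C\sqrt{Nk}$ for all $k\ge1$, and $\Lambda_k\ge c\sqrt{Nk}$ for $1\le k\le cN$.
\end{lem}

\begin{proof}
We may assume that $k\le N$. By concavity, for every $\theta>0$,
\[
\Psi(-\theta f_k)\le\theta\ep_k\Lambda_k\le-\Psi(\theta f_k).
\]
The upper bound now follows from Proposition~\ref{cost}.

For the lower bound take $\theta=x_0/k$. By Proposition~\ref{exist}, with probability at least $1/2$ there is a configuration $\sigma$ with
\[
H_N(\sigma^*)-H_N(\sigma)<2x_0\ep_k=\rho(\sigma,\sigma^*).
\]
The summit which \eqref{ekeland} attaches to $\sigma$ is then different from $\sigma^*$. Since $\sigma^*$ is always a summit, \eqref{summit} gives $\Psi(-\theta f_k)\ge\log(3/2)$. Hence $\Lambda_k\ge ck/\ep_k=c\sqrt{Nk}$.
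\end{proof}

The upper bound in the lemma implies that
\[
\sum_{j<k}j\lambda_j\le C\sqrt{Nk},\qquad \sum_{j\ge k}\lambda_j\le C\sqrt{N/k}.
\]
For an integer $r$ with $rk\le cN$, the lower bound therefore gives
\[
c\sqrt{Nrk}\le\Lambda_{rk}\le2C\sqrt{Nk}+rk\sum_{k\le j\le r^2k}\lambda_j .
\]
We fix a large constant $r$ and put $Q=r^2$. For $1\le k\le cN$, with a smaller constant $c$, we obtain
\begin{equation}\label{window}
c\sqrt{N/k}\le\sum_{k\le j\le Qk}\lambda_j\le C\sqrt{N/k}.
\end{equation}

The process $J(t)$ is stationary. Its derivative at time $t$ is an independent copy of $J(t)$. Almost surely the path avoids any given subspace of codimension two. So the ground state jumps from $\one$ across a cut $S$ exactly when $\Delta(S)$ crosses zero downwards while all the other cuts are positive.

The derivative of $\Delta(S)$ is a centred Gaussian of variance $j(N-j)/N$, where $j=|S|$. By Rice's formula for marked crossings \cite[Chapter 6]{AW}, the expected number of such jumps in $[0,1]$ is
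\[
\PP(\K)\,\lambda(S)\sqrt{\frac{j(N-j)}{2\pi N}} .
\]
We sum over the cuts of size $j$ and over the $2^{N-1}=1/\PP(\K)$ possible ground states. The expected number of avalanches of size $j$ is thus
\[
\lambda_j\sqrt{\frac{j(N-j)}{2\pi N}} .
\]
For $k\le j\le\min(Qk,N/2)$ the square root is of order $\sqrt k$. Now \eqref{window} finishes the proof of Theorem~\ref{drop}. \qed

\end{document}
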